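\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\mathop{\rm Tr}}

\begin{document}
\title{On the height of the largest barriers in the Sherrington-Kirkpatrick spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scale of the largest free energy barrier in the Sherrington-Kirkpatrick model of $N$ Ising spins a little below $T_c$, and with it the longest relaxation time of single spin flip dynamics. For small fixed $\tau=T_c/T-1$ we prove that, with probability tending to one, the logarithm of this time lies between $(1/288-o_\tau(1))N\tau^5$ and $CN\tau^5$. The upper bound applies to every division of the configuration space and assumes nothing about the mechanism of the transitions. The largest barriers thus exceed by a factor of order $1/\tau$ the scale $N\tau^6$ found by the instanton method for a slowly cooled state.
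\end{abstract}
\maketitle

A glass relaxes slowly because its configuration space contains regions which can be left only through a rare fluctuation. In the Sherrington-Kirkpatrick (SK) model \cite{SK} such regions are associated with solutions of the Thouless-Anderson-Palmer (TAP) equations \cite{TAP}, whose mean number is exponentially large below $T_c$ \cite{BM}. Much less is known about the barriers between them.

Ioffe and Sherrington \cite{IS} derived instanton equations for a state prepared by slow cooling and found numerically a solution with action of order $N\tau^6$; they left open what other barriers exist. The method was later applied to spherical models \cite{LI}. The barriers between equilibrium states are believed to grow only as $N^{1/3}$ \cite{third}. On the rigorous side, recent preprints give a bounded relaxation time above $T_c$ \cite{gap}, a mixing time $N^{2/3+o(1)}$ at $T_c$ \cite{crit}, and stretched exponential bounds below $T_c$ for typical equilibrium initial states \cite{typ}. Sellke \cite{Sellke} proved that extensive barriers exist at sufficiently low temperature. None of these works fixes the scale of the largest barrier near $T_c$; direct comparison with the critical point bounds it only by $O(N\tau)$. In this Letter we find this scale by proving matching bounds.

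Let $W$ be a symmetric matrix of independent centred Gaussians, with variance $1/N$ off the diagonal and $2/N$ on it. For $\beta=1+\tau$ and $A\subset\{\pm1\}^N$ put
\[
H(\sigma)=\tfrac12\sigma\cdot W\sigma,\qquad
Z_A(y)=\sum_{\sigma\in A}e^{\beta H(\sigma)+y\cdot\sigma},\qquad Z_A=Z_A(0).
\]
Each spin is updated at unit rate by the heat bath rule in zero field, and $t_{\rm rel}$ is the inverse spectral gap. Let $\partial A$ consist of the configurations, inside or outside $A$, which have a neighbour on the other side. The largest barrier is
\[
{\cal B}=\max\{\ln(Z_A/Z_{\partial A}):\ 0<Z_A\le Z_{A^c}\}.
\]
Our result is the following. {\it There are absolute constants $\tau_0,C>0$ such that for each fixed $0<\tau<\tau_0$, with probability tending to one as $N\to\infty$,
\begin{equation}
\Big(\frac1{288}-o_\tau(1)\Big)\tau^5N\ \le\ {\cal B},\ \ln t_{\rm rel}\ \le\ C\tau^5N, \label{main}
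\end{equation}
where $o_\tau(1)\to0$ as $\tau\to0$. The same bounds hold for the logarithm of the mixing time from the worst initial state.}

Throughout, $\tau$ is small and fixed, and $c,C$ are positive constants independent of $\tau$ and $N$. The letter $\varepsilon$ denotes errors which can be made arbitrarily small, at fixed $\tau$, by choosing auxiliary parameters before letting $N\to\infty$. We write ``w.h.p.'' for ``with probability tending to one''.

We may assume $\|W\|\le3$, which fails with probability at most $e^{-cN}$. Then flipping $k$ spins changes $H$ by at most $6\sqrt{kN}$. Cheeger's inequality gives ${\cal B}-o(N)\le\ln t_{\rm rel}\le2{\cal B}+o(N)$, and the mixing time lies between $ct_{\rm rel}$ and $CNt_{\rm rel}$. So it suffices to treat ${\cal B}$. Also, the set $\partial_\varepsilon A$ of configurations within $\varepsilon N$ flips of $\partial A$ satisfies
\begin{equation}
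Z_{\partial_\varepsilon A}\le e^{C\sqrt\varepsilon N}Z_{\partial A}. \label{thick}
\end{equation}

The exponent can be anticipated by a simple estimate, which is not part of the proof. Suppose that the magnetization, of mean square $q\sim\tau$, is spread over the top $\alpha N$ eigenvectors of $W$. This costs a free energy $q\alpha^{2/3}$ per spin, while optimizing the quartic term of the entropy over these modes gains $q^2\alpha^{1/2}$. The two balance at $\alpha\sim\tau^6$. Thus $N\tau^6$ is the number of soft modes, but the relief of the landscape which they span is $N\tau^5$.

The proof uses Gaussian observation of the spins (stochastic localization) \cite{SL} and a martingale driven by the inverse TAP Hessian, as in the algorithms of \cite{PHA}. Uniform trace and determinant estimates, together with an entropy inequality for TAP solutions, were used above $T_c$ in \cite{gap}. The device of gaining uniformity from many replicas is taken from \cite{CPS}. We derive below the versions that we need.

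We begin with the TAP free energy. For $m\in[-1,1]^N$ let $m_i=\tanh h_i$, $u_i=1-m_i^2$ and $U={\rm diag}(u_i)$. Angular brackets denote the average over sites, and
\begin{gather*}
q=\av{m^2},\qquad b=\beta^2\av u,\qquad\lambda=\beta^2\av{u^2},\\
F(m)=\beta H(m)+\sum_i(\ln2\cosh h_i-h_im_i)+\tfrac14N\beta^2(1-q)^2 .
\end{gather*}
Then $\nabla F=\beta Wm-h-bm$ and $\nabla^2F=-{\cal H}+2\beta^2mm^T/N$, with ${\cal H}=U^{-1}+b-\beta W$. Plefka's condition is $\lambda\le1$.

Define matrices $L_{-1}=0$, $L_0=1$, $L_{k+1}=\beta WUL_k-bUL_{k-1}$. For fixed $k,l$, with probability at least $1-e^{-cN}$,
\begin{equation}
N^{-1}\Tr L_l^TDL_k=\delta_{kl}\lambda^k\av D+o(1) \label{orth}
\end{equation}
simultaneously for all $m$ and all diagonal $D$ with $\|D\|\le1$. Indeed, for given $m,D$ only planar Wick pairings contribute to the mean. The recursion subtracts those which contain a pair inside one factor $L$, leaving the single nested pairing. On $\|W\|\le3$ the left side is $O(1/N)$-Lipschitz in the underlying standard Gaussians. A fixed deviation therefore has probability $e^{-\Omega(N^2)}$, which permits a union bound over a net of $e^{O(N)}$ pairs $(m,D)$.

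Put $L=\sum_{k\le\ell}L_k$, $K=UL$ and $\Lambda=\sum_{k\le\ell}\lambda^k$. The recursion gives ${\cal H}K=1-L_{\ell+1}+bUL_\ell$. Hence, up to $o(N)$,
\begin{equation}
\Tr K=N\av u,\qquad \Tr DKK^T=N\Lambda\av{Du^2},\qquad
\Tr K^T{\cal H}K=N\av u(1+\lambda^{\ell+1}). \label{tr}
\end{equation}
Moreover, w.h.p.\ and uniformly in $m$ with $\lambda\le1$,
\begin{equation}
|\det(1+bU-\beta WU+E)|\le\exp N(b^2/2\beta^2+\varepsilon) \label{det}
\end{equation}
whenever $E$ is the sum of a matrix of sufficiently small norm and a matrix of bounded rank and norm. To see this, pass along a subsequence to the limiting joint moments of $W$ and $U$, with normalized trace ${\rm tr}$. By (\ref{orth}), for $0\le a<1$ the operator $1+a^2bU-a\beta WU$ has inverse $\sum a^kL_k$, of $L^2$ norm at most $(1-a^2)^{-1/2}$. This bound is integrable in $a$, so we may differentiate the regularized log-determinant and then remove the regularization. The derivative is ${\rm tr}[(2abU-\beta WU)\sum a^kL_k]=ab\av u$, with integral $b^2/2\beta^2$. Upper semicontinuity of the log-determinant in the distribution of singular values gives (\ref{det}).

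Next we attach actual spin configurations to each $m$ with $\lambda\le1$. Run the martingale $dm_t=K(m_t)\,dB_t$ from $m_0=m$, where $B$ is a standard Brownian motion. The map $K$ is Lipschitz in the Hilbert-Schmidt norm, uniformly in $N$. Its $i$th row vanishes at $m_i=\pm1$, so $m_t$ stays in the cube. At a time $t_0$ draw independent spins with means $m_{t_0,i}$, and call the result $\sigma(m)$. The probability $p_A(m)$ that $\sigma(m)\in A$ is continuous in $m$.

{\it (A) Given $\varepsilon$ and $R$, one can fix $t_0$ and $\ell$ so that the following holds with probability at least $1-e^{-cN}$, for all $A$, all $m$ with $\lambda\le1$ and all $|y|\le R\sqrt N$. W.h.p.\ over $\sigma(m)$ we have $|y\cdot(\sigma(m)-m)|\le\varepsilon N$. If $p_A(m)$ exceeds a positive number independent of $N$, then
\begin{equation}
\ln Z_A(y)\ge F(m)+y\cdot m-\varepsilon N. \label{A}
\end{equation}
If $p_A(m)=1/2$, then (\ref{A}) also holds with $\partial_\varepsilon A$ in place of $A$.}

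To prove this, note that by It\^o's formula and (\ref{orth}), up to errors that vanish in probability,
\[
d\av{\sqrt u}=-\tfrac12\Lambda\av{\sqrt u}\,dt,\qquad dq=\Lambda\av{u^2}\,dt,\qquad
d\lambda=\beta^2\Lambda\av{u^2(6m^2-2)}\,dt .
\]
Thus $\av{\sqrt u}\le e^{-t/2}+o(1)$ and $q$ increases. While $q\le1/10$ we have $d\lambda\le-\Lambda\,dt$, and afterwards $\lambda\le\beta^2(1-q)\le0.95$. Since $\Lambda\ge(\ell+1)\lambda^{\ell+1}$ for $\lambda\le1$,
\[
\int_0^{t_0}\lambda^{\ell+1}dt\le\frac1{\ell+1}+t_0\,(0.95)^\ell+o(1).
\]
Let $dY=m_t\,dt+dB$ with $Y_0=0$. The path $m_t$ is a function of the path $Y$, and $e^{\sigma\cdot Y_{t_0}-Nt_0/2}$ has mean one under Wiener measure. So Girsanov's formula gives, with $\sigma=\sigma(m)$,
\[
Z_A(y)\ge\E\,1_A(\sigma)\exp\Big[\beta H(\sigma)+(y+Y_{t_0})\cdot\sigma-\tfrac12Nt_0-\int m_t\cdot dY+\tfrac12\int|m_t|^2dt\Big].
\]
Replacing $\beta H(\sigma)$ by $F(m_{t_0})$, and $\sigma$ by $m_{t_0}$ elsewhere, costs at most $C(1+R+t_0)e^{-t_0/4}N$ w.h.p. The resulting exponent, as a process in time, starts at $F(m)+y\cdot m$. Its martingale part has quadratic variation $O(N)$, and by (\ref{tr}) its drift is at least
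\[
\Tr K-\tfrac12\Tr K^T{\cal H}K-\tfrac12N\av u=-\tfrac12N\av u\lambda^{\ell+1}+o(N).
\]
Taking $t_0$ and then $\ell$ large proves (\ref{A}). The assertion about $y\cdot\sigma(m)$ follows because $y\cdot m_t$ has quadratic variation $O(N)$.

For the last assertion, rotate $B$ into an independent copy in $k$ equal angular steps. By Gronwall's inequality each step changes $m_{t_0}$ by $O(N/k^2)$ in mean square. If $t_0$ and then $k$ are large, with probability at least $7/8$ every step flips fewer than $\varepsilon N$ spins of $\sigma(m)$. With probability $1/4$ the first configuration is in $A$ and the last is not. All the configurations have the same law, so $p_{\partial_\varepsilon A}(m)\ge1/8k$, and (\ref{A}) applies.

To stay inside Plefka's region we use the functional
\[
\Phi(m)=F(m)+N\kappa\ln(1-\lambda)\le F(m),
\]
with $\kappa>0$ chosen small after all other tolerances. We call $m$ a {\it state in the field} $y$ if it is a critical point of $\Phi+y\cdot m$ with at most one positive Hessian eigenvalue. It then satisfies
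\begin{equation}
\beta Wm+y=h+bm-\xi\,mu,\qquad \xi=4\beta^2\kappa/(1-\lambda). \label{tap}
\end{equation}
We claim that $\xi\le C\sqrt\kappa$ for all states. Take $\ell=\lceil\kappa^{-1/2}\rceil$; the claim is clear if $1-\lambda\ge1/\ell$. Otherwise $q\le1/10$ and $\Lambda\ge\ell/4$. The form $\xi\,{\rm diag}(1-3m^2)-{\cal H}$ is nonpositive on a subspace of codimension two. Testing it with $K$ and using (\ref{tr}) gives $\xi\Lambda\av{u^2(1-3m^2)}\le2+o(1+\xi)$. The average is at least $1-5q\ge1/2$, which proves the claim.

Consequently the Jacobian of (\ref{tap}) with respect to $h$ obeys (\ref{det}). The last term of (\ref{tap}), and the difference $\Phi-F$ at a state, affect the exponents below only by $\varepsilon N$. We omit them from now on.

We now count the states in a field $y=y_0+\sqrt\eta\,g$, where $g$ is a standard Gaussian vector, $0<\eta\le\tau$, $|y_0|\le R\sqrt N$, and we keep only $|g|\le4\sqrt N$. By the area formula and (\ref{det}), the $g$-average of a nonnegative sum over states is bounded by the corresponding integral over $h$ with weight
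\begin{equation}
e^{N(b^2/2\beta^2+\varepsilon)}\,\varphi_\eta(h+bm-\beta Wm-y_0). \label{area}
\end{equation}
Here $\varphi_\eta$ is the density of $\sqrt\eta\,g$. We shall average (\ref{area}) over $W$, conditionally on its action (of norm at most 3) on a subspace ${\cal V}$ of bounded dimension. Let $P$ project onto ${\cal V}^\perp$, and set
\[
d=Pm,\quad x'=m-d,\quad z=P(h-y_0-\beta Wx'),\quad \Delta=\av{d^2}\le q,\quad\gamma=\beta^2\Delta+\eta,\quad\rho=\eta/\gamma .
\]
For the present we assume that $\Delta$ is bounded below independently of $N$. The TAP equation projects to $z+bd=\beta PWd+\sqrt\eta\,Pg$. Define $\delta,\omega,S$ by
\[
\av{zd}=\gamma(\av u+\delta),\qquad\sqrt\eta\,\av{gd}=\eta(\av u+\omega/\beta^2),\qquad\beta\av{d\,Wd}=2\Delta(b+S),
\]
so that $\beta^2\delta=\rho\omega+2(1-\rho)S$. The components of $\beta PWd+\sqrt\eta\,Pg$ orthogonal to $d$ are independent with variance $\gamma$. Adding the costs of $\av{d\,Wd}$ and $\av{gd}$, the averaged weight has exponent per spin
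\[
\frac{b^2}{2\beta^2}-\frac12\ln2\pi\gamma-\frac{\av{z^2}-\av{zd}^2/\Delta}{2\gamma}-\frac{(b+S)^2}{\beta^2}-\frac{\eta(\av u+\omega/\beta^2)^2}{2\Delta},
\]
apart from the Gaussian density of the component of $g$ in ${\cal V}$.

The vectors $x'$ and $h-z$ range over bounded sets of bounded dimension. We can therefore divide the domain into a number of cells independent of $N$, in each of which these vectors and all the site averages used are constant up to $\varepsilon$. The log-volume of a cell is at most the sum of the entropies of the one-site marginals of its uniform measure. Let brackets now include the average over these marginals, and let $I$ be the mean relative entropy of $z_i$ with respect to ${\cal N}(0,\gamma)$. Collecting terms, a cell contributes at most $e^{N(\Sigma+\varepsilon)}$, where
\begin{equation}
\Sigma=-I+\beta^{-2}\big[S^2-\tfrac12\rho(\omega-2S)^2\big]. \label{Sigma}
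\end{equation}

For any $s<1$ the map $z\mapsto\zeta=z-sd$ is increasing, with derivative $1-su$. If $I_s\ge0$ is the same relative entropy for $\zeta$, a change of variables gives
\[
I=I_s+s\delta-s^2\Delta/2\gamma-\av{\psi(su)},\qquad \psi(a)=-\ln(1-a)-a .
\]
With $\omega_s=\omega-2S+s$ and $G(s)=\beta^2\av{\psi(su)}-s^2/2$, this turns (\ref{Sigma}) into the identity
\begin{equation}
\beta^2\Sigma=(S-s)^2-\tfrac12\rho\omega_s^2+G(s)-\beta^2I_s. \label{id}
\end{equation}
From it we deduce the basic estimate, in which $a_+=\max(a,0)$.

{\it (B) Let $\lambda\le1$. If $q>40\tau$ or $S>100\tau$, then $\Sigma\le-c(\rho\omega_+^2+qS^2)$. Otherwise
\begin{equation}
\Sigma\le C(\tau\gamma)^3-c\big[\rho(\omega-S)^2+\rho S_+^2+\min(S^2,|S|^3)+I_S\big]. \label{small}
\end{equation}
In particular, in all cases,}
\begin{equation}
\Sigma\le-c\rho\omega_+^2+C(\tau\gamma)^3\,1_{q\le40\tau}. \label{B}
\end{equation}

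For $S\le0$ take $s=S$, so that $\omega\le\omega_s$, and use $\psi(-a)\le a^2/2-c\min(a^2,a^3)$ for $a\ge0$. If $q>40\tau$, then $1-\lambda\ge q/2$ and $G\le-qS^2/4$. If $q\le40\tau$, most $u_i$ exceed $1/2$ and $G\le-c\min(S^2,|S|^3)$. Both assertions follow.

For $S>0$ and $0\le s<1$, the power series of $\psi$ gives
\begin{equation}
G(s)\le\frac{s^2}2\Big[\lambda\,\frac{1-s/3}{1-s}-1\Big]. \label{G}
\end{equation}
Write $\av{\zeta^2}=\gamma(1+t)^2$ with $t\ge-1$. Then $I_s\ge t+t^2/2-\ln(1+t)\ge t^2/2$. The inequality $\av{\zeta d}^2\le\av{\zeta^2}\Delta$ yields $b+2S-s+\rho\omega_s\le\beta\sqrt{1-\rho}\,(1+t)$. Another use of Cauchy-Schwarz gives
\[
{\cal E}\equiv\tfrac12(\beta^2t^2+\rho\omega_s^2)\ge\tfrac12(2S-s-s_0)_+^2,\qquad s_0=\beta\sqrt{1-\rho}-b,
\]
and $\beta^2\Sigma\le(S-s)^2-{\cal E}+G(s)$. Choose $s=\min(S,(s_0)_+,3/4)$. Then $(S-s)^2\le\frac34{\cal E}$, except when $s=3/4$. In that case, maximizing over $S$,
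\begin{equation}
(S-s)^2-\tfrac34{\cal E}\le\tfrac34(s_0-\tfrac34)^2\le\tfrac34(\tfrac14+\tau)^2<0.05 . \label{cap}
\end{equation}
In every case $S-s\le C(\sqrt{\cal E}+s)$ and $\omega=\omega_s+2(S-s)+s$.

Suppose that $q>40\tau$, and put $\hat s=\min(\beta-b,3/4)\ge3q/4$. Since $s\le\hat s$ and $\lambda\le b\le\beta-\hat s$, the bracket in (\ref{G}) is at most $-\hat s/3+4\tau\le-q/10$. When $s=3/4$ it gives $G<-0.06$, which outweighs (\ref{cap}). Thus $\beta^2\Sigma\le-{\cal E}/4-cqs^2$. As $s>0$ requires $s_0>0$ and hence $\rho<2q$, the assertion follows.

If $q\le40\tau$ and $S>100\tau$, then $s=(s_0)_+\le41\tau$, $G\le C\tau^3$ and ${\cal E}\ge2(S-s)^2\ge S^2/2$. So $\beta^2\Sigma\le-{\cal E}/4$, and the assertion again follows.

There remains the case $q\le40\tau$, $0<S\le100\tau$, where we take $s=S$ instead. Put $r=\sqrt{I_s}$. We may assume $r\le1$, since otherwise (\ref{id}) gives (\ref{small}) at once. At each site $m_i=M(c_i+\zeta_i)$ with a constant $c_i$, where
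\begin{equation}
M(a)=\tanh(a+sM(a)),\qquad M'=u/(1-su),\qquad|M''|\le C|M| . \label{M}
\end{equation}
Talagrand's inequality \cite{Tal} states that the squared quadratic transport distance from ${\cal N}(0,\gamma)$ is at most $2\gamma$ times the relative entropy. So we can replace every $\zeta_i$ by a Gaussian, changing $m$ by at most $Cr\sqrt\gamma$ in root mean square. For Gaussian input, the first Hermite coefficient and the Poincar\'e inequality give
\[
{\rm Var}\,M\ge\gamma(\E M')^2\ge\gamma\big(\E M'^2-C\gamma\,\E M^2\big).
\]
We average this over sites, using $\av{M^2}\le C\tau$ and $M'^2=u^2(1+2s)+O(sM^2+s^2)$. The result is
\[
1-\rho=\beta^2\Delta/\gamma\ge\lambda(1+2s)-C(\tau s+\tau\gamma+r).
\]
Since $\lambda\ge1-C\tau$, it follows that $1-\lambda\ge1.9s+\rho-C(\tau\gamma+r)$. Now (\ref{G}) gives
\[
G\le\tfrac12s^2[\lambda-1+0.7s]\le-0.6s^3-\tfrac12\rho s^2+Cs^2(\tau\gamma+r).
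\]
Young's inequality and (\ref{id}) yield (\ref{small}), completing the proof of (B).

We draw two conclusions from (B). Let $\eta_0=C_0\tau^5$ and $\eta_1=C_0\tau^6$, with $C_0$ a large absolute constant.

{\it (C) W.h.p.\ over $W$ and $g$, the values of $\Phi+y\cdot m$ at all states in the field $y=\sqrt{\eta_0}\,g$ lie in one interval of length $C\tau^5N$.}

Here ${\cal V}=\{0\}$, $z=h$ and $\Delta=q\ge\tau/2$, the last by Plefka's condition. By Markov's inequality only cells with $\Sigma\ge-\varepsilon$ are occupied. If $q>40\tau$, then (B) and (\ref{Sigma}) force $S$ and $I$ to vanish with $\varepsilon$, so $h$ becomes Gaussian with variance $\gamma=\beta^2q+\eta_0$. The bound $\tanh^2a\le a^2/(1+2a^2/3)$ and Jensen's inequality then give $q\le4\tau$, a contradiction. The case $S>100\tau$ is excluded directly by (B). Hence (\ref{small}) applies and gives
\[
|S|\le C\tau^2,\qquad I_S\le C\tau^6,\qquad|\omega|\le C\tau .
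\]
By Talagrand's inequality and $|m-h|\le|h|^3/3$, the variable $h$ is within $C\tau^{7/2}$, in root mean square, of a centred Gaussian $\tilde h$ of variance $V=\gamma/(1-S)^2$. Let $Q(V)=\E\tanh^2\tilde h=V-2V^2+O(V^3)$. Then $q=Q(V)+O(\tau^4)$, so $V-\beta^2Q(V)=O(\tau^3)$ and $V=\tau+O(\tau^2)$.

The TAP equation gives
\[
N^{-1}(F+y\cdot m)=\ln2+\av{\Theta(h)}+\tfrac14\beta^2(1-q^2)+\tfrac12\av{ym},\qquad\Theta(h)=\ln\cosh h-\tfrac12h\tanh h .
\]
The last term is $\eta_0(\av u+\omega/\beta^2)/2=O(\tau^5)$. Since $|\Theta'|\le C|h|^3$ and $|\Theta''|\le C$, replacing $h$ by $\tilde h$ in the others costs $O(\tau^5)$. The resulting function of $V$ has derivative $\frac12(V-\beta^2Q)Q'=O(\tau^3)$ on an interval of length $O(\tau^2)$. This proves (C).

The second conclusion limits how strongly any choice of state can follow a small random change of the field. For $x\in[-1,1]^N$ define
\[
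X(m,g)=\sqrt\eta\,g\cdot(m-x)-\eta N\av u-\tfrac1{10}\eta|m-x|^2-\eta^2N .
\]

{\it (D) There is an absolute $\theta>0$ such that w.h.p., simultaneously for all $|y_0|\le R\sqrt N$ and all $x$,
\begin{equation}
\E_g\exp\big[\theta\max_mX(m,g)\big]\le e^{\varepsilon N}, \label{D}
\end{equation}
where the maximum is over states in the field $y_0+\sqrt\eta\,g$. This holds for $\eta=\eta_0$, and also for $\eta=\eta_1$ if $\av{x^2}\ge1/2$.}

The region $|g|>3\sqrt N$ is negligible, because $X\le2\sqrt{\eta N}|g|$. A small change of $y_0$ can be absorbed into $g$. It therefore suffices to treat $(y_0,x)$ in a fine net, of size $e^{O(N)}$. For each net point we show that the $n$th power of the left side of (\ref{D}), restricted to the event on which (\ref{det}) and the bound on $\xi$ hold, has mean at most $e^{n\varepsilon N+o(N)}$ for every fixed $n$. Markov's inequality with $n$ large then beats the size of the net.

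Write the $n$th power using $n$ independent copies of $g$, and inspect their maximizers in turn, starting from ${\cal V}={\rm span}(x)$. Call a copy new if its $\Delta$ exceeds a small cutoff, and then add its maximizer to ${\cal V}$. For a copy which is not new,
\[
X\le\tfrac52|(1-P)g|^2+\varepsilon\sqrt N|g|,
\]
so for $\theta<1/5$ its average over $g$ costs only $e^{\varepsilon N}$. For each of the $2^n$ patterns, bound the maxima in the new copies by sums over states and apply (\ref{area}). Then average over $W$, from the last new copy to the first. The earlier factors depend only on the action of $W$ on the current ${\cal V}$, so our conditional count applies at each step.

Since $x\in{\cal V}$, we have $|m-x|^2=|x'-x|^2+N\Delta$. The component of $g$ in ${\cal V}$ gains at most $\theta^2\eta|x'-x|^2/2$ in the exponent. The exponent per spin of one new copy is therefore at most
\begin{align*}
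&\Sigma+\theta\eta\omega/\beta^2+\tfrac12\theta^2\eta\av{(x'-x)^2}-\theta\eta\big(\tfrac1{10}\av{(m-x)^2}+\eta\big)\\
&\qquad\le C(\tau\gamma)^3\,1_{q\le40\tau}-\tfrac1{20}\theta\eta\big(\av{(m-x)^2}+\eta\big).
\end{align*}
We used (\ref{B}), the bound $\theta\eta\omega_+-c\rho\omega_+^2\le C\theta^2\eta\gamma$, and took $\theta$ small. When $q\le40\tau$ we have $(\tau\gamma)^3\le C\tau^5(\Delta+\eta)\le C'\tau^6$; if also $\av{x^2}\ge1/2$, then $\av{(m-x)^2}\ge1/4$. For large $C_0$ the exponent is thus nonpositive in both cases, which proves (D).

We can now prove the upper bound in (\ref{main}). Put $t_1=12\ln(1/\tau)$ and $R=2t_1+2$. Fix $W$ for which (A) and (D) hold and for which (C) holds with probability at least $1/2$ over $g$. Suppose that some $A$ with $Z_A\le Z_{A^c}$ has a barrier larger than $2C_1\tau^5N$, with $C_1$ a large constant. By (\ref{thick}), the set $\partial=\partial_\varepsilon A$ has $Z_\partial\le e^{-C_1\tau^5N}Z_A$. Define
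\[
f(y)=\max\{\Phi(m)+y\cdot m:\ \lambda<1,\ p_A(m)\ge1/2\}.
\]
This function is convex and $\sqrt N$-Lipschitz, and its gradient is the maximizer for almost every $y$. If $f(y)>\ln Z_\partial(y)+\varepsilon N$, then by (A) the maximizer has $p_A>1/2$. It is then a local maximum. It lies in the open cube because the entropy has infinite slope at the faces, so it is a state.

The plan is to show that $f$ accounts for the weight of $A$ up to $C\tau^5N$. This is easy in a strong field which pins the spins, and we follow the difference as the field is removed. Consider the functions
\[
t\mapsto N^{-1}\E_B\big[\ln Z_A(t\sigma+B_t)-f(t\sigma+B_t)\big],\qquad\sigma\in A .
\]
They are bounded and equicontinuous on $[0,t_1]$, uniformly in $N$. So there is $A'\subset A$, with $Z_{A'}/Z_A$ bounded below independently of $N$, on which they agree within $\varepsilon$. Draw $\sigma$ from the Gibbs measure restricted to $A'$, and put
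\[
Y_t=t\sigma+B_t,\qquad\bar m_t=\E(\sigma|Y_t),\qquad q_t=\E\av{\bar m_t^2},\qquad
e(t)=N^{-1}\E\big[\ln Z_{A'}(Y_t)-f(Y_t)\big].
\]
The density of $Y_t$ relative to $B_t$ is $e^{-Nt/2}Z_{A'}(y)/Z_{A'}$. Hence $Z_\partial(Y_t)/Z_{A'}(Y_t)$ has mean $Z_\partial/Z_{A'}$, and $Z_A(Y_t)/Z_{A'}(Y_t)$ has bounded mean. Together with Gaussian concentration at fixed $\sigma$, the latter shows that $\ln Z_{A'}(Y_t)-f(Y_t)$ is w.h.p.\ within $\varepsilon N$ of $Ne(t)$. Therefore
\begin{equation}
e(t)\le C_1\tau^5/2\quad\Longrightarrow\quad m=\nabla f(Y_t)\ \text{is w.h.p.\ a state.} \label{boot}
\end{equation}
At $t=t_1$ we may take $m=\sigma$ in the definition of $f$. This bounds $Ne(t_1)$ by the conditional entropy of $\sigma$ given $Y_{t_1}$. The sign of a coordinate of $Y_{t_1}$ is wrong with probability at most $\tau^6$, so $e(t_1)\le\tau^5$.

Use $\eta=\eta_1$ for $t\ge3$ and $\eta=\eta_0$ for $\eta_0\le t<3$. Set
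\[
x=\bar m_{t-\eta},\qquad y_0=Y_{t-\eta}+\eta x,\qquad\sqrt\eta\,g=Y_t-y_0=B_t-B_{t-\eta}+\eta(\sigma-x).
\]
For $t\ge3$ we have $\av{x^2}\ge1/2$ w.h.p. Indeed, $1-\av{x^2}$ is the optimal conditional mean square error, while the signs of $Y_{t-\eta}$ already achieve an error below $1/3$. By Girsanov's formula, the conditional law of $g$ given $Y_{t-\eta}$ has mean relative entropy at most $\eta N(q_t-q_{t-\eta})/2$ with respect to the standard Gaussian. While (\ref{boot}) applies, (D) and the entropy inequality give
\begin{equation}
\theta\,\E X(m,g)\le\tfrac12\eta N(q_t-q_{t-\eta})+\varepsilon N . \label{DV}
\end{equation}
The exceptional events contribute $o(N)$, since $X/N$ is bounded in $L^2$. Gaussian integration by parts gives
\[
\frac d{dt}\frac{\E\ln Z_{A'}(Y_t)}N=\frac{1+q_t}2,\qquad
\frac d{dt}\frac{\E f(Y_t)}N=\E\av{\sigma m}+\frac{\E\av{(B_t-B_{t-\eta})(m-x)}}{2\eta}.
\]
Inserting (\ref{DV}) and replacing $\sigma$ by its conditional mean, we find
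\[
e'(t)\ge\E\Big\langle\tfrac12(m-\bar m_t)^2+\tfrac12(\bar m_t-x)(m-x)-\tfrac1{20}(m-x)^2\Big\rangle-\frac\eta2-\frac{q_t-q_{t-\eta}}{4\theta}-\varepsilon .
\]
The quadratic form in the brackets is nonnegative. Since $q_t$ increases and lies in $[0,1]$, the other terms have total integral at most $C(\eta_0+t_1\eta_1)\le C\tau^5$. This constant does not depend on $C_1$. Integrating down from $t_1$, the hypothesis of (\ref{boot}) therefore never fails if $C_1$ is large, and $e(\eta_0)\le C\tau^5$.

Now $f(Y_{\eta_0})$ and $f(B_{\eta_0})$ differ by at most $\eta_0N$. By Gaussian concentration, for $y=B_{\eta_0}$ we have w.h.p.
\begin{equation}
f(y)\ge\ln Z_A-C\tau^5N . \label{high}
\end{equation}
The same argument applies to $A^c$, whose weight is at least that of $A$. On the other hand $\E Z_\partial(y)=e^{\eta_0N/2}Z_\partial$. So by (A), w.h.p.\ every $m$ with $p_A(m)=1/2$ satisfies
\begin{equation}
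\Phi(m)+y\cdot m\le\ln Z_A-(C_1-C)\tau^5N . \label{low}
\end{equation}
Fix $y$ for which these statements and (C) hold, and for which all critical points of $\Phi+y\cdot m$ are nondegenerate; the last condition holds almost surely by Sard's theorem. We then have two local maxima at the level (\ref{high}), one on each side of the surface $p_A=1/2$.

The region $\lambda<1$ of the open cube is connected: one can push all $|m_i|$ close to one and then reverse the coordinates one at a time. Join the two maxima by a path in it. Under the gradient ascent flow, the points attracted to critical points with two or more positive eigenvalues form manifolds of codimension at least two, so we can choose the path to avoid them. The flow stays in a compact set, because $\Phi\to-\infty$ as $\lambda\to1$ and the gradient points inward near the faces. After a long time the whole path lies above the lowest state, up to an arbitrarily small error. The global maximum is a state, so by (C) the whole path lies above $\ln Z_A-C\tau^5N$. But it must cross $p_A=1/2$, which contradicts (\ref{low}) for large $C_1$. Hence ${\cal B}\le2C_1\tau^5N$.

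We turn to the lower bound. We construct approximate TAP solutions lying strictly inside Plefka's region by the second moment method, which was used for critical points of spherical models in \cite{Subag}. Fix $0<j<1/2$ and put $s=\frac23(1+j)\tau^2$; constants may now depend on $j$. Let $z\sim{\cal N}(0,\gamma)$, $m=M(z)$ with $M$ as in (\ref{M}), and $h=z+sm$. The equation $\gamma=\beta^2q$, $q=\E m^2$, has a solution $\gamma=\tau+O(\tau^2)$, which we use. Write $z=\sqrt\gamma\,x$ and
\[
m=\sqrt q\,\big(c_1x+\sqrt\nu\,\chi(x)\big),\qquad c_1^2=1-\nu,
\]
where $\chi$ is odd, normalized and orthogonal to $x$. Let $H_k$ be the normalized Hermite polynomials. Expanding $M$ gives $\nu=\frac23\tau^2+O(\tau^3)$, and $\chi=-H_3+O(\tau)$ in every $L^p$, $p<\infty$, together with its derivative.

It follows that $\beta^2\E M'^2=1+2\nu+O(\tau^3)$. By (\ref{M}) this also equals $\lambda(1+2s)+O(\tau^3)$, so
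\[
\lambda=1-2j\nu+O(\tau^3)<1,\qquad\beta^2\,\E\frac{u^2}{1-su}=1+(1-j)\nu+O(\tau^3).
\]
Integration by parts now gives
\begin{equation}
\E hm-bq=sq\,[2+(1-j)\nu]+O(\tau^6). \label{hm}
\end{equation}
For this law, with $\eta\to0$, we have $I_s=0$ and $S=s+O(\tau^4)$ in (\ref{id}). Its complexity is therefore
\[
\Sigma_1=\tfrac13\nu^3(1+j)^2(1-2j)+O(\tau^7)>0 .
\]

Let ${\cal T}$ be the set of vectors $h$ for which the empirical law of $h-s\tanh h$ is within $o(1)$ of ${\cal N}(0,\gamma)$ in quadratic transport distance. The tolerance decreases slowly enough that an independent sample belongs to ${\cal T}$ w.h.p. Consider
\[
\Omega=\int_{\cal T}dh\ \varphi_\eta(h+bm-\beta Wm),
\]
with $\eta$ now arbitrarily small at fixed $\tau$. The computation leading to (\ref{Sigma}) gives $N^{-1}\ln\E\Omega=\Sigma_1-b^2/2\beta^2$ up to $\varepsilon$. In the probability measure defined by the integrand of $\E\Omega$, the matrix $W$ is conditioned on $\beta Wm=h+bm-\sqrt\eta\,g$, where $|g|\le2\sqrt N$ w.h.p.

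We first show that in this measure $m$ is surrounded by a barrier, by bounding its Franz-Parisi potential \cite{FP}. Let $A=\{\sigma\cdot m>\alpha qN\}$ with $0<\alpha<1$, and put $w=1-\alpha^2$. On $\partial A$, up to $\varepsilon N$,
\[
\beta H(\sigma)=\alpha\,\sigma\cdot h+\tfrac12N\alpha^2(bq-\av{hm})+\beta H'(\sigma-\alpha m),
\]
where $H'$ is an independent copy of $H$ and $\av{(\sigma-\alpha m)^2}=1-\alpha^2q$. Guerra's interpolation \cite{Guerra} bounds the mean free energy from above by replacing $H'$ with a Gaussian field of any variance $\bar q\ge0$ and adding $N\beta^2(1-\alpha^2q-\bar q)^2/4$. We then release the constraint on $\sigma\cdot m$ with a multiplier $k-\alpha s$. With $x_1$ an independent standard Gaussian, concentration gives w.h.p.
\begin{align*}
\frac{\ln Z_{\partial A}-F(m)}N\le{}&\E\ln\frac{\cosh(\alpha z+km+\beta\sqrt{\bar q}\,x_1)}{\cosh h}-(k-\alpha s)\alpha q+\frac w2(\E hm-bq)\\
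&+\frac{\beta^2}4\big[(1-\alpha^2q-\bar q)^2-(1-q)^2\big]+\varepsilon .
\end{align*}

Take $\beta^2\bar q=\gamma w+v$, with $k,v=O(\tau^2)$, and let $z_\alpha=\alpha z+\sqrt{\gamma w}\,x_1$, which has the law of $z$. We have $\tanh z=(1-s)m+O(\tau^{7/2})$ in $L^2$, and $\E M(z)M(z_\alpha)=q\alpha(1-\nu w)+O(\tau^4)$. Hence, up to $O(\tau^6)$,
\begin{align*}
\E\ln\cosh(z_\alpha+km)-\E\ln\cosh z&=kq\alpha(1-s-\nu w)+\tfrac12k^2q,\\
\E\ln\cosh h-\E\ln\cosh z&=sq-\tfrac12s^2q .
\end{align*}
The terms containing $v$ are, to the same accuracy,
\[
\tfrac12v\big[q-\E\tanh^2(z_\alpha+km)\big]+\tfrac14v^2(\beta^{-2}-1+4q)=qv(s-k\alpha)+\tfrac12qv^2 .
\]
Using (\ref{hm}), the terms of order $\tau^3$ cancel and the bound becomes
\[
\tfrac12q\big[k^2-2k\alpha(s+v+\nu w)+(s+v)^2+w(1-j^2)\nu^2\big]+O(\tau^6).
\]
For $k=\alpha\nu$ and $s+v=\alpha^2\nu$ the leading term equals $\frac12q\nu^2w(w-j^2)$. Choosing $w=j^2/2$, we obtain
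\begin{equation}
\ln Z_{\partial A}\le F(m)-\big(j^4\tau^5/18-C\tau^6\big)N . \label{dip}
\end{equation}
By (A), $\ln Z_A\ge F(m)-\varepsilon N$, and $Z_A\le Z_{A^c}$ by spin reversal. So it remains to show that such an $m$ exists.

Let $\Omega'$ be the part of $\Omega$ on which $|g|\le2\sqrt N$ and (\ref{dip}) holds. We have shown that $\E\Omega'=(1-o(1))\E\Omega$, and we claim that
\begin{equation}
\E\Omega'^2\le e^{\varepsilon N}(\E\Omega)^2 . \label{second}
\end{equation}
Classify the pairs $m,m'$ by $\bar r=\av{mm'}/q$. For close pairs, $1-\bar r^2\le c_0$, we condition on $Wm$ and apply (\ref{B}) to $m'$ with ${\cal V}={\rm span}(m)$. Here $\Delta\le c_0q+o(1)$, so $\Sigma\le Cc_0^3\tau^6\le\Sigma_1$ if the constant $c_0$ is small. The integral over $h'$ is thus at most $e^{\varepsilon N}\E\Omega$. The region where $\Delta$ is below a cutoff $\Delta_0$ contributes at most $(C\Delta_0/\eta)^{N/2}$ by its volume alone, which is negligible for small $\Delta_0$.

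For the other pairs, let $\pi$ be a limiting joint empirical law of $(x,x')$; its marginals are standard Gaussian. Let ${\cal N}_r$ be the Gaussian law with these marginals and correlation $r$, and set
\begin{gather*}
r=\E_\pi xx',\qquad J={\rm KL}(\pi\|{\cal N}_r),\qquad a=\tfrac12\sqrt\nu\,\E_\pi[x\chi(x')+x'\chi(x)],\\
\Gamma=r-\bar r=\nu\big(r-\E_\pi\chi(x)\chi(x')\big)-2c_1a .
\end{gather*}
We compute the Gaussian density in the orthogonal directions $m\pm m'$. It factorizes, except for the component of $W(m+m')$ along $m-m'$ and that of $W(m-m')$ along $m+m'$. These two are positively correlated while their prescribed values have opposite signs, so ignoring the correlation gives an upper bound. Since $h+bm=z+(b+s)m$, the exponent per spin relative to $(\E\Omega)^2$ is at most $\Xi+\varepsilon$, where
\begin{gather*}
\Xi=-{\rm KL}(\pi\|{\cal N}_{\bar r})+\frac14\sum_\pm\Big[\Big(\delta_0\pm\frac{c_1\Gamma+a}{1\pm\bar r}\Big)^2-\delta_0^2\Big],\\
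\delta_0=c_1-\frac{b+s}\beta=(1-j^2)\nu^2+O(\tau^5).
\end{gather*}
With $t_\pm=\pm\Gamma/(1\pm\bar r)$ we have
\[
{\rm KL}(\pi\|{\cal N}_{\bar r})=J+\tfrac12\sum_\pm[t_\pm-\ln(1+t_\pm)]\ge J+\sum_\pm(t_\pm^2/4-t_\pm^3/6).
\]
Therefore
\begin{equation}
\Xi\le-J+\frac{1+\bar r^2}{2(1-\bar r^2)^2}\,(a^2+2c_1a\Gamma-\nu\Gamma^2)+\frac{t_+^3+t_-^3}6-\delta_0\,\frac{\bar r\,(c_1\Gamma+a)}{1-\bar r^2}. \label{Xi}
\end{equation}

By Cauchy-Schwarz and the bound on the Hellinger distance by $\sqrt J$, the means of a function under $\pi$ and ${\cal N}_r$ differ by at most $C\sqrt J$ times the sum of its $L^2$ norms under these laws. The fixed marginals control these norms, so
\[
|a|\le C\tau\sqrt J,\qquad\Gamma=\nu r(1-r^2)+O(\tau\sqrt J+\tau^3|r|),\qquad|\Gamma|\le C\tau .
\]
Then (\ref{Xi}) gives $\Xi\le-J/2+C\tau^6r^2$, and only $J\le C\tau^6r^2$ needs attention. In that range
\begin{equation}
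\Xi\le-J+a\nu r\,\frac{1+r^2}{1-r^2}-\nu^3r^2\Big[\frac12+\frac{3r^2}2+\frac{r^4}3+1-j^2\Big]+O(\tau^7r^2). \label{Xi2}
\end{equation}
Here $a=-\sqrt\nu\,(\E_\pi\Psi+O(\tau\sqrt J))$, with $\Psi=\frac12[xH_3(x')+x'H_3(x)]$. Quadratic polynomials, and the function $H_4(x)+H_4(x')$, have the same means under $\pi$ and ${\cal N}_r$, so we may project them out of $\Psi$. By Wick's theorem the variance that remains under ${\cal N}_r$ is
\[
V_r=\frac{1+6r^2+r^4}2-\frac{2r^2(1+r^2)^2}{1+r^4}=\frac{(1-r^2)^2(1+4r^2+r^4)}{2(1+r^4)} .
\]
Apply the entropy inequality to a bounded truncation of the projected function, and the Hellinger bound to its tail. This gives $J\ge(1-o_\tau(1))(\E_\pi\Psi)^2/2V_r$, uniformly for our range of $r$. Maximizing (\ref{Xi2}) over $\E_\pi\Psi$, we find
\[
\Xi\le\nu^3r^2\Big[\frac{2r^4}{1+r^4}-\frac{r^4}{12}-\frac54+j^2+o_\tau(1)\Big]\le\nu^3r^2\Big[j^2-\frac13+o_\tau(1)\Big]\le0 ,
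\]
because the first bracket is largest at $r^2=1$. This proves (\ref{second}).

Thus $\Omega'>0$ with probability at least $e^{-\varepsilon N}$, which exceeds the failure probability of (A). With probability of this order, ${\cal B}\ge(j^4\tau^5/18-C\tau^6)N$. But ${\cal B}$ is $C\sqrt N$-Lipschitz in the standard Gaussians defining $W$, and $\varepsilon$ is arbitrarily small at fixed $\tau$. By Gaussian concentration the same bound, with a larger $C$, holds w.h.p. Letting $j\to1/2$ slowly as $\tau\to0$ gives the constant $1/288$ and completes the proof of (\ref{main}).

In conclusion, the largest barrier of the SK model near $T_c$, and the logarithm of its longest relaxation time, are of order $N\tau^5$. This does not contradict the instanton of \cite{IS}, which describes one particular state reached by slow cooling, but it shows that $N\tau^6$ is not the top of the barrier distribution. We have not proved that ${\cal B}/N$ converges, and the two constants in (\ref{main}) do not match. It also remains open whether any cooling schedule of subexponential duration can reach the deep traps constructed here.

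\end{document}
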